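\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{deff}[thm]{Definition}
\newtheorem{intrthm}{Theorem}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Paley inequalities for gradients]{Paley inequalities for gradients with application to the isomorphic theory of Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By iterating a weighted decomposition of Johnson--Schechtman type, we prove a Paley inequality on the Sobolev space $W^{1,1}(\T^d)$, and we find the exact range of exponents in which such an inequality can hold. It follows that $W^{1,1}(\T^d)$ fails the Dunford--Pettis property for all $d\geq 2$, that it contains a complemented copy of $\ell^2$ if and only if $d\geq 4$, and that $W^{1,1}(\T^2)$, $W^{1,1}(\T^3)$, $W^{1,1}(\T^4)$ are pairwise non-isomorphic. We also show that every $1$-summing operator from $C^1(\T^2)$ to a Hilbert space is compact, which answers a question of Pe\l czy\'nski. For $d\geq 4$, in contrast, $C^1(\T^d)$ admits a $1$-summing surjection onto $\ell^2$.
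\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical inequality of Paley \cite{paley} asserts that
\begin{equation}\label{eq:paley}
\Big(\sum_n |\widehat f(2^n)|^2\Big)^{\frac12}\lesssim \|f\|_{L^1},\qquad f\in H^1(\T).
\end{equation}
It shows that $H^1$ has a complemented subspace isomorphic to $\ell^2$, so $H^1$ fails the Dunford--Pettis property. Restricted to the disc algebra, the same coefficients define a $1$-summing surjection onto $\ell^2$. Nothing of this kind can happen in $L^1$ or $C(K)$, which makes \eqref{eq:paley} a basic tool for telling spaces of analytic functions from the classical ones, see \cite{wojt}.

The spaces $W^{1,1}(\T^d)$ and $C^1(\T^d)$ sit inside $L^1$ and $C(K)$ in a similar way, since gradients form the range of a Calder\'on--Zygmund projection. It is therefore natural to look for a counterpart of \eqref{eq:paley}. Pe\l czy\'nski and Wojciechowski \cite{PWpaley} determined which anisotropic Sobolev spaces carry a translation invariant Paley projection. The space $W^{1,1}(\T^d)$ is not among them, see also \cite{woj}. This says nothing about operators which are not translation invariant, and Pe\l czy\'nski \cite[Problem (II)]{pel} asked whether there is any $1$-summing surjection from $C^1(\T^2)$ onto an infinite-dimensional Hilbert space.

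Two other questions are closely related. Bourgain \cite{bourgDP} proved the Dunford--Pettis property for Sobolev spaces in the uniform norm, and Lipschitz-free spaces over $\R^d$ were recently treated by Mason \cite{mason}. To our knowledge, the case of $W^{1,1}(\T^d)$ has remained undecided. Secondly, Kislyakov \cite{kis} showed that $W^{1,1}(\T^2)$ is not isomorphic to $L^1$, hence not to $W^{1,1}(\T)$. We know of no earlier result which distinguishes two of the spaces $W^{1,1}(\T^d)$ with $d\geq2$. The survey \cite{PWsurvey} gives the background.

We now describe our results. The dimension enters them through the following condition on an exponent $q\in(1,\infty)$:
\begin{equation}\label{eq:range}
q\geq 3\ \text{ if } d=2,\qquad q>2\ \text{ if } d=3,\qquad q\geq 2\ \text{ if } d\geq 4.
\end{equation}
The first one is a Paley inequality. Its more precise Orlicz form is Theorem \ref{thm:orlicz}.

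\begin{intrthm}\label{A}
Let $d\geq2$. There are $\varphi_n\in C^\infty(\T^d)$ with $\|\varphi_n\|_\infty\leq 2^{-n}$, $\sup_n\|\nabla\varphi_n\|_\infty<\infty$ and $\inf_n\|\nabla\varphi_n\|_2>0$ such that, for every $q$ satisfying \eqref{eq:range},
\begin{equation}\label{eq:main}
\Big(\sum_n\Big|\int_{\T^d}\nabla\varphi_n\cdot\nabla u\dd x\Big|^q\Big)^{\frac1q}\lesssim_q\|\nabla u\|_1,\qquad u\in W^{1,1}(\T^d).
\end{equation}
\end{intrthm}

No other choice of functionals gives a larger range of exponents.

\begin{intrthm}\label{B}
If $d\geq 2$ and $q\in(1,\infty)$ does not satisfy \eqref{eq:range}, then every bounded operator $W^{1,1}(\T^d)\to\ell^q$ is completely continuous.
\end{intrthm}

Together, these theorems yield an isomorphic invariant which depends on the number of variables.

\begin{intrthm}\label{C}
Let $d\geq2$.
\begin{enumerate}
\item[(i)] $W^{1,1}(\T^d)$ fails the Dunford--Pettis property.
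\item[(ii)] $W^{1,1}(\T^d)$ contains a complemented copy of $\ell^2$ if and only if $d\geq4$.
\item[(iii)] If $m\in\{2,3\}$ and $d>m$, then $W^{1,1}(\T^d)$ is not isomorphic to a complemented subspace of $W^{1,1}(\T^m)$.
\end{enumerate}
\end{intrthm}

Finally, the answer to Pe\l czy\'nski's question is negative, although it becomes positive in four variables.

\begin{intrthm}\label{D}
Every $1$-summing operator $C^1(\T^2)\to\ell^q$, $1<q<3$, is compact. In particular, no $1$-summing operator maps $C^1(\T^2)$ onto an infinite-dimensional Hilbert space. If $d\geq4$, there is a $1$-summing surjection $C^1(\T^d)\to\ell^2$.
\end{intrthm}

We do not decide the corresponding question for $C^1(\T^3)$, and our invariant does not separate the spaces $W^{1,1}(\T^d)$, $d\geq 4$, from each other.

The scheme of the proof of Theorem \ref{A} resembles one in Rzeszut's work on $U$-statistics \cite{rz}. The Johnson--Schechtman inequality \cite{JS} cuts each of a family of independent summands into a part estimated in $L^1$ and a part estimated in $L^2$. When this is done in one variable after another, the cut depends on the remaining variables. The idea of \cite{rz} is to treat the cut as a weight and to remove this dependence by passing to its conditional expectation. For us, widely separated scales play the role of independent variables. At each scale we cut an oscillating field into a part with linear cost and a part with quadratic cost, and the cut depends on all coarser scales. We then replace the cost by its mean, which no longer depends on them. The theorems of \cite{rz} do not apply directly, because this replacement has to preserve the divergence. The required weighted inequality is Lemma \ref{lem:cell}.

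Other ingredients also have precedents. Bounded functions with prescribed data are built one scale at a time by Fournier \cite{fournier} and by Bourgain and Brezis \cite{BB}. Homogeneous Bellman functions are used to disprove $L^1$ estimates by Kirchheim and Kristensen \cite{KK}. The splitting of a gradient into parts tangent and normal to a measure is due to Bouchitt\'e, Buttazzo and Seppecher \cite{BBS}.

Section \ref{sec:review} collects the known facts that we need. Section \ref{sec:weighted} contains the weighted inequality and the proof of Theorem \ref{A}. In Section \ref{sec:cc} we prove the converse, allowing an arbitrary measure in place of the Lebesgue measure. Theorems \ref{C} and \ref{D} are deduced in Section \ref{sec:appl}.

\section{Review of notation and known facts}\label{sec:review}

\textbf{Notation.} Throughout, $d\geq2$ and $\T^d=\R^d/\Z^d$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $d$. The Euclidean norm is $|\cdot|$, the norms $\|\cdot\|_p$ refer to the Lebesgue measure, and $\|u\|_{W^{1,1}}=\|u\|_1+\|\nabla u\|_1$. Divergence is understood in the sense of distributions, and $q'$ is the exponent conjugate to $q$. We use real scalars. The complex versions of our theorems follow by complexifying the operators we construct and restricting given operators to real functions.

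\textbf{Limits.} We fix a free ultrafilter on $\N$, and the symbol $\lim_n$ always denotes the limit along it. By the Arzel\`a--Ascoli theorem, a bounded equicontinuous sequence of functions on a compact set converges uniformly in this sense. For such sequences, $\lim_n$ commutes with integration.

\textbf{Operators.} An operator is completely continuous if it maps weakly null sequences to norm null sequences. A Banach space has the Dunford--Pettis property if all weakly compact operators defined on it are completely continuous. The map $u\mapsto(u,\nabla u)$ embeds $C^1(\T^d)$ in the space of continuous functions on $d+1$ copies of $\T^d$. Hence, by the Pietsch theorem \cite[III.F]{wojt}, an operator $T$ on $C^1(\T^d)$ is $1$-summing if and only if, for some finite Borel measure $w$ on $\T^d$,
\begin{equation}\label{eq:pietsch}
\|Tu\|\leq\int_{\T^d}\big(|u|+|\nabla u|\big)\dd w,\qquad u\in C^1(\T^d).
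\end{equation}

\textbf{Truncation.} The next theorem expresses the $K$-closedness of $(W^{1,1},W^{1,\infty})$ in $(L^1,L^\infty)$, see \cite{DS}. It is the usual Lipschitz truncation \cite[Section 6.6.3]{EG}.

\begin{thm}\label{thm:trunc}
For $u\in W^{1,1}(\T^d)$ and $L>0$ there is a Lipschitz function $v$ with $\|\nabla v\|_\infty\lesssim L$ and $\|\nabla u-\nabla v\|_1\lesssim\int_{\{|\nabla u|>L\}}|\nabla u|\dd x$.
\end{thm}

\begin{cor}\label{cor:trunc}
Let $\varepsilon>0$ and let $\mathcal A\subset W^{1,1}(\T^d)$ be a bounded set with uniformly integrable gradients.
\begin{enumerate}
\item[(i)] There is a bounded set $\mathcal B\subset C^1(\T^d)$ such that each $u\in\mathcal A$ satisfies $\|u-v\|_{W^{1,1}}\leq\varepsilon$ for some $v\in\mathcal B$.
\item[(ii)] If $u_n\in\mathcal A$ and $\lim_n\|u_n\|_1=0$, there is a bounded sequence $(v_n)$ in $C^1(\T^d)$ with $\lim_n\|v_n\|_\infty=0$ and $\|u_n-v_n\|_{W^{1,1}}\leq2\varepsilon$.
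\end{enumerate}
\end{cor}

\begin{proof}
For (i), apply Theorem \ref{thm:trunc} with large $L$, add a constant to $v$ so that $u-v$ has mean zero, use the Poincar\'e inequality and mollify $v$. For (ii), take $\tilde v_n$ given by (i). The uniform limit $v=\lim_n\tilde v_n$ is Lipschitz. It is also the limit of $\tilde v_n-u_n$ in $L^1$, so $\|v\|_{W^{1,1}}\leq\varepsilon$ by lower semicontinuity. Put $v_n=\tilde v_n-v*k_n$, where $(k_n)$ is a smooth nonnegative approximate identity.
\end{proof}

\textbf{Multipliers.} The Riesz transforms are bounded on $L^r(\R^d)$ for $1<r<\infty$, and linear changes of variables preserve multiplier norms on $\R^d$. Transference to the torus \cite[Chapter VII]{SW} gives the following.

\begin{thm}\label{thm:riesz}
Let $1<r<\infty$ and let $D$ be an invertible matrix. The multiplier equal to $(D\xi)(D\xi)^{\mathsf T}/|D\xi|^2$ at $\xi\in\Z^d\setminus\{0\}$ and to $0$ at the origin is bounded on $L^r(\T^d,\R^d)$, with a bound depending only on $r$ and $d$.
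\end{thm}

\textbf{Singular measures.} The last fact is needed only for Theorem \ref{D}. It is a special case of a theorem of De Philippis and Rindler \cite{DPR}, and a form of Alberti's rank one theorem \cite{alb}.

\begin{thm}\label{thm:rank}
Let $w$ be a finite Borel measure on $\T^2$ with singular part $w_s$. If $z,z'\in L^\infty(w,\R^2)$ and both $\dv(zw)$ and $\dv(z'w)$ are finite measures, then $\det(z,z')=0$ almost everywhere with respect to $w_s$.
\end{thm}

\section{A weighted inequality and its iteration}\label{sec:weighted}

For $0\leq a\leq1$, let $\Phi(a)$ be the mean value of $\min(a,a^2/|y|^2)$ over the unit ball of $\R^{d-1}$. Then $\Phi$ is increasing, $a^2\leq\Phi(a)\leq a$, and
\begin{equation}\label{eq:Phi}
\Phi(a)\simeq\int_0^1\frac{a^2t^{d-2}}{a+t^2}\dd t\simeq
\begin{cases}
a^{3/2}&\text{for }d=2,\\
a^2\log(e/a)&\text{for }d=3,\\
a^2&\text{for }d\geq4.
\end{cases}
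\end{equation}
Thus \eqref{eq:range} says exactly that $\Phi(a)\lesssim_q a^{q'}$ on $[0,1]$.

Fix a nonzero smooth function $\chi:\R^d\to[0,1]$ supported in the open unit ball. Our building blocks are the spherical waves
\[
\psi_\lambda(x)=\lambda^{-1}\chi(x)\sin\big(\lambda|x|^2/2\big),\qquad\lambda\geq1.
\]
Adding $a\nabla\psi_\lambda$ to a constant unit field may increase its supremum norm by a multiple of $|a|$. We show that a divergence free correction reduces this to about $\Phi(|a|)$, whatever the direction of the constant field.

\begin{lem}\label{lem:cell}
There is a constant $C=C(d)$ with the following property. If $R\geq1$, $v\in\R^d$, $|v|\leq R$, $|a|\leq1$ and $\lambda\geq1$, then there is a bounded field $G:\R^d\to\R^d$, supported in $\{|x|<3\}$, such that $\dv G=a\Delta\psi_\lambda$ and
\begin{equation}\label{eq:cell}
\|v+G\|_\infty\leq R\big(1+C\Phi(|a|)+C\lambda^{-1}\big).
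\end{equation}
\end{lem}

\begin{proof}
Dividing $v$ and $a$ by $R$, we may assume $R=1$. The set of those $v$ for which $G$ exists is convex, so we may assume that $v=\theta$ is a unit vector. We also assume $a\neq0$. Write $x=y+t\theta$ with $y\perp\theta$, and put
\[
m(y)=\min\big(|a|,a^2/|y|^2\big),\qquad \overline m=\Phi(|a|).
\]

First we cut the wave. Fix a smooth $\zeta_0:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and use the weight $\zeta(x)=\zeta_0(|a|^{-1/2}|y|)$. The matrix field
\[
A(x)=\chi(x)\zeta(x)\frac{t}{|y|^2}\big(\theta y^{\mathsf T}-y\theta^{\mathsf T}\big)
\]
is smooth and antisymmetric. It vanishes unless $|x|<1$ and $|y|\geq|a|^{1/2}$, so its first derivatives are $O(1/|a|)$. Moreover,
\[
A(x)x=\chi\zeta\Big(t\theta-\frac{t^2}{|y|^2}y\Big)=\chi\zeta\Big(x-\frac{|x|^2}{|y|^2}y\Big).
\]
By antisymmetry, the field $z_1$ with coordinates $\lambda^{-1}\sum_j\partial_j\big(A_{ij}\sin(\lambda|x|^2/2)\big)$ is divergence free. Differentiating, we get
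\begin{equation}\label{eq:P}
a(\nabla\psi_\lambda-z_1)=P+O(\lambda^{-1}),\qquad
P=a\chi\cos\Big(\frac{\lambda|x|^2}2\Big)\Big((1-\zeta)x+\zeta\frac{|x|^2}{|y|^2}y\Big),
\end{equation}
uniformly in $x$, $a$ and $\theta$.

Let $|x|\leq1$. The second summand of $P$ is orthogonal to $\theta$, and the first vanishes for $|y|\geq2|a|^{1/2}$. Hence $|\theta\cdot P|\leq4m(y)$. We also have $|P|^2\leq m(y)$. Indeed, $|P|\leq|a|$ when $|y|\leq|a|^{1/2}$, and $|P|\leq|a|/|y|$ otherwise. Therefore, on all of $\R^d$,
\begin{equation}\label{eq:cost}
2\theta\cdot P+2|P|^2\leq10\,m(y)\one_{\{|x|\leq1\}}.
\end{equation}

Next we replace the cost $m$ by its mean. For $y\perp\theta$ define
\[
W(y)=\one_{\{|y|\leq1\}}\,y\int_0^1\big(m(sy)-\overline m\big)s^{d-2}\dd s.
\]
The integral vanishes for $|y|=1$ by the definition of $\Phi$, so $W$ is Lipschitz. In polar coordinates on $\theta^\perp$ one finds $\dv W=(m-\overline m)\one_{\{|y|\leq1\}}$. Both $|W|$ and $|\dv W|$ are at most $|a|$. Take a smooth $\eta:\R\to[0,1]$, equal to $1$ on $[-1,1]$, supported in $[-2,2]$ and satisfying $|\eta'|\leq2$. The field
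\[
z_2(x)=\eta'(t)W(y)-\eta(t)\big(m(y)-\overline m\big)\one_{\{|y|\leq1\}}\,\theta
\]
is divergence free and supported in $\{|x|^2\leq5\}$. It satisfies
\[
|z_2|^2\leq5a^2\leq5\overline m,\qquad \theta\cdot z_2\leq\overline m-m(y)\one_{\{|x|\leq1\}}.
\]
Together with \eqref{eq:cost}, this gives
\[
|\theta+P+5z_2|^2\leq1+2\theta\cdot P+2|P|^2+10\,\theta\cdot z_2+50|z_2|^2\leq1+260\,\overline m.
\]
By \eqref{eq:P}, the field $G=a(\nabla\psi_\lambda-z_1)+5z_2$ has the required properties.
\end{proof}

Given positive integers $M_n$, divide $\T^d$ into cubes of side $1/M_n$ centred at the points $j/M_n$, $j\in\Z^d$. On the cube centred at $j/M_n$ put
\begin{equation}\label{eq:phi}
\varphi_n(x)=\frac1{6M_n}\psi_{2^n}(6M_nx-6j).
\end{equation}
The bound \eqref{eq:cell} does not depend on the direction of $v$, so we can apply it to one scale after another.

\begin{thm}\label{thm:orlicz}
The integers $M_n$ can be chosen so that, for all $n$ and all $a_1,\ldots,a_n\in[-1,1]$, there is a field $V$ on $\T^d$ with $\dv V=\sum_{i\leq n}a_i\Delta\varphi_i$ and
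\[
\|V\|_\infty\leq R_n:=\prod_{i\leq n}\big(1+C\Phi(|a_i|)+(C+2)2^{-i}\big).
\]
Consequently, for $u\in W^{1,1}(\T^d)$,
\begin{equation}\label{eq:orlicz}
\Big|\sum_{i\leq n}a_i\int_{\T^d}\nabla\varphi_i\cdot\nabla u\dd x\Big|\lesssim\exp\Big(C\sum_{i\leq n}\Phi(|a_i|)\Big)\|\nabla u\|_1.
\end{equation}
\end{thm}

\begin{proof}
We use induction, starting from $V=0$ and $R_0=1$. Suppose that $M_1,\ldots,M_{n-1}$ have been chosen. Take a smooth probability density $k$ on $\T^d$ such that
\[
\sum_{i<n}\|\nabla\varphi_i-k*\nabla\varphi_i\|_\infty\leq2^{-n}.
\]
Let $V$ be the field corresponding to $a_1,\ldots,a_{n-1}$. Then $|k*V|\leq R_{n-1}$, and the Lipschitz constant of $k*V$ is at most $R_{n-1}\|\nabla k\|_1$. This is bounded independently of the $a_i$. Hence we can choose $M_n$, independently of the $a_i$, so that $k*V$ oscillates by at most $2^{-n}$ on every cube of side $1/M_n$.

Let $G_j$ be given by Lemma \ref{lem:cell} for $R=R_{n-1}$, $v=(k*V)(j/M_n)$, $a=a_n$ and $\lambda=2^n$. Define $G(x)=G_j(6M_nx-6j)$ on the cube centred at $j/M_n$. Each piece is supported in the interior of its cube, so $\dv G=a_n\Delta\varphi_n$. The field
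\[
k*V+G+\sum_{i<n}a_i(\nabla\varphi_i-k*\nabla\varphi_i)
\]
has the required divergence, and its norm is at most
\[
R_{n-1}\big(1+C\Phi(|a_n|)+C2^{-n}\big)+2\cdot2^{-n}\leq R_n.
\]
This completes the induction. Inequality \eqref{eq:orlicz} follows for smooth $u$ by integration by parts, and in general by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The upper bounds on $\varphi_n$ and $\nabla\varphi_n$ are clear from \eqref{eq:phi}. No $\varphi_n$ is constant, and by the Riemann--Lebesgue lemma
\[
\|\nabla\varphi_n\|_2^2=6^{-d}\int_{\R^d}|\nabla\psi_{2^n}|^2\dd x\longrightarrow\frac{6^{-d}}2\int_{\R^d}\chi^2|x|^2\dd x>0.
\]
Under \eqref{eq:range}, we have $\sum\Phi(|a_i|)\lesssim_q1$ whenever $\sum|a_i|^{q'}\leq1$. Taking the supremum over such sequences in \eqref{eq:orlicz} gives \eqref{eq:main}.
\end{proof}

\section{Complete continuity of operators into $\ell^q$}\label{sec:cc}

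We treat Theorems \ref{B} and \ref{D} in a common setting. Let $w=\rho\dd x+w_s$ be a finite Borel measure on $\T^d$, where $\rho\geq1$ and $w_s$ is carried by a Borel set $S$ of Lebesgue measure zero. Let $X$ be the closure of $\{(u,\nabla u):u\in C^1(\T^d)\}$ in $L^1(w)\oplus_1L^1(w,\R^d)$. We fix $1<q<\infty$, an operator $T:X\to\ell^q$ of norm at most $1$, and disjointly supported unit vectors $e_n\in\ell^{q'}$.

\begin{deff}
A bounded sequence $f=(f_n)$ in $L^1(w,\R^d)$ is admissible if $\lim_nf_n=0$ weakly and
\begin{equation}\label{eq:adm}
\lim_n\dist\big((0,\beta f_n),X\big)=0\quad\text{for every }\beta\in L^\infty(w).
\end{equation}
In this case we choose $x_n\in X$ with $\lim_n\|x_n-(0,f_n)\|=0$ and put
\[
b(f)=\lim_n\langle e_n,Tx_n\rangle.
\]
\end{deff}

Admissible sequences form a module over $L^\infty(w)$. The functional $b$ is well defined and linear, and $|b(f)|\leq\lim_n\|f_n\|_{L^1(w)}$. We will be concerned with sequences $(v_n)$ such that
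\begin{equation}\label{eq:vn}
v_n\in C^1(\T^d),\qquad\sup_n\|v_n\|_{C^1}<\infty,\qquad\lim_n\|v_n\|_\infty=0.
\end{equation}
Then $f_n=\nabla v_n$ satisfies \eqref{eq:adm}. For smooth $\beta$ this is seen by considering $\beta v_n$, and a general $\beta$ can be approximated by smooth functions in $L^1(w)$. Our aim is to show that $b$ vanishes on such gradients.

The next lemma is the only place where the geometry of $\ell^q$ is used.

\begin{lem}\label{lem:support}
For each $N\in\N$ there is a Borel function $h:\T^d\times\R^d\to\R$, sublinear and $1$-Lipschitz in the second variable, such that for every admissible $f$ and every $\theta\in L^1(w,\R^d)$,
\begin{equation}\label{eq:support}
N^{-\frac1{q'}}\,b(f)\leq\frac2N\int|\theta|\dd w+\lim_n\int\big(h(x,\theta+f_n)-h(x,\theta)\big)\dd w.
\end{equation}
\end{lem}

\begin{proof}
Put $a=N^{-1/q'}$. For a set $\sigma\subset\N$ with $N$ elements, the functional $aT^*\sum_{n\in\sigma}e_n$ on $X$ has norm at most $1$. By the Hahn--Banach theorem it is represented by a pair $(F^0_\sigma,F_\sigma)$ of functions with $|F^0_\sigma|\leq1$ and $|F_\sigma|\leq1$. For smaller sets, including the empty one, we define by downward induction
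\[
(F^0_\sigma,F_\sigma)=\lim_n\big(F^0_{\sigma\cup\{n\}},F_{\sigma\cup\{n\}}\big)
\]
in the weak$^*$ topology. Since $(e_n)$ is weakly null, this pair again represents $aT^*\sum_{n\in\sigma}e_n$. Choose Borel representatives bounded by $1$ everywhere, and let
\[
h_k(x,v)=\sup_{|\sigma|=k}F_\sigma(x)\cdot v,\qquad 0\leq k\leq N.
\]

Fix $k\geq1$ and $\varepsilon>0$. The supremum is over a countable family, so there is a finite Borel partition $(E_\sigma)$ of $\T^d$, indexed by some sets $\sigma$ with $k-1$ elements, such that
\[
\sum_\sigma\int_{E_\sigma}F_\sigma\cdot\theta\dd w\geq\int h_{k-1}(x,\theta)\dd w-\varepsilon.
\]
For $n\notin\sigma$, the difference of the pairs attached to $\sigma\cup\{n\}$ and $\sigma$ has norm at most $2$ and represents $aT^*e_n$. By \eqref{eq:adm} and the weak convergence of $f_n$ to $0$, it follows that
\[
\lim_n\int_{E_\sigma}F_{\sigma\cup\{n\}}\cdot(\theta+f_n)\dd w=\int_{E_\sigma}F_\sigma\cdot\theta\dd w+a\,b(\one_{E_\sigma}f).
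\]
The integrand on the left is at most $h_k(x,\theta+f_n)$. Summing over $\sigma$ and letting $\varepsilon\to0$, we get
\[
a\,b(f)\leq\lim_n\int h_k(x,\theta+f_n)\dd w-\int h_{k-1}(x,\theta)\dd w.
\]
Now average over $k=1,\ldots,N$. Since $h_N(x,\theta)-h_0(x,\theta)\leq2|\theta|$, we obtain \eqref{eq:support} with $h=\frac1N\sum_{k=1}^Nh_k$.
\end{proof}

A sublinear function is linear along rays. Thus the last term of \eqref{eq:support} is small when $f_n$ is nearly parallel to $\theta$, and it remains to decompose a gradient into admissible pieces of nearly constant direction.

\subsection{The singular part}
Here the pieces can be given exactly constant direction at each point, so we take this case first.

\begin{thm}\label{thm:sing}
Let $d=2$. If $f$ is admissible and $\sup_n\|f_n\|_{L^\infty(w)}<\infty$, then $b(\one_Sf)=0$.
\end{thm}

\begin{proof}
Every pair $(z^0,z)$ in the annihilator $X^\perp$ satisfies $\dv(zw)=z^0w$. Take a weak$^*$ dense sequence $(z_j^0,z_j)$ in the unit ball of $X^\perp$. By Theorem \ref{thm:rank}, for $w_s$-almost every $x$ all the vectors $z_j(x)$ lie on one line through the origin. Hence there are Borel unit fields $\tau\perp\nu$ such that $z_j\cdot\nu=0$ almost everywhere with respect to $w_s$, for all $j$. By the Hahn--Banach theorem, $(0,\one_Sg\nu)\in X$ for all $g\in L^1(w)$. It follows that the sequence $\one_S(f_n\cdot\nu)\nu$ is admissible. So is $\one_S(f_n\cdot\tau)\tau$, because the two add up to $\one_Sf_n$.

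It therefore suffices to consider an admissible sequence $g=(g_n\theta)$, where $\theta$ is a Borel unit field and $|g_n|\leq1$. In this case
\[
h(x,\theta+g_n\theta)-h(x,\theta)=g_nh(x,\theta),
\]
so the limit in \eqref{eq:support} is $0$. Applying \eqref{eq:support} to $\pm g$ gives $|b(g)|\leq2N^{-1/q}w(\T^d)$ for every $N$. Thus $b(g)=0$.
\end{proof}

\subsection{The absolutely continuous part}
Let $\mathrm d\omega$ be the uniform probability measure on the unit sphere of $\R^d$. For $0<\alpha\leq1$ and a unit vector $\omega$, let $D_\omega$ be the symmetric matrix which fixes $\omega$ and multiplies $\omega^\perp$ by $\alpha^{-1}$. Fix a smooth even probability density $\pi$ on $\R^d$ supported in $\{|z|\leq\frac14\}$.

\begin{lem}\label{lem:taylor}
Let $h:\R^d\to\R$ be sublinear and $1$-Lipschitz. Put
\[
h^\omega(y)=\int h(\omega+D_\omega^{-1}z+y)\pi(z)\dd z,
\]
and let $\delta(\omega)$ be the mean value of $h(\omega+D_\omega^{-1}z)-h(\omega)$ over $\{|z|\leq\frac12\}$. Then $\delta\geq0$ and $\int\delta(\omega)\dd\omega\leq\alpha^2$. Moreover, for all $y\in\R^d$ and $r\geq1$,
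\begin{equation}\label{eq:taylor}
h^\omega(y)-h^\omega(0)-\nabla h^\omega(0)\cdot y\leq C'\delta(\omega)|D_\omega y|^2+4^r|D_\omega y|^r,
\end{equation}
where $C'$ depends only on $d$.
\end{lem}

\begin{proof}
Take a linear functional $l\leq h$ with $l(\omega)=h(\omega)$. The function $g(z)=(h-l)(\omega+D_\omega^{-1}z)$ is nonnegative and $2$-Lipschitz, and its mean value over $\{|z|\leq\frac12\}$ is $\delta(\omega)$. In particular, $\delta(\omega)\geq0$, and the second derivatives of $g*\pi$ are $O(\delta(\omega))$ on $\{|z|\leq\frac14\}$. The functions $h^\omega(y)$ and $(g*\pi)(D_\omega y)$ differ by an affine function. So \eqref{eq:taylor} follows from Taylor's formula when $|D_\omega y|\leq\frac14$. Otherwise its left hand side is at most $4|D_\omega y|\leq4^r|D_\omega y|^r$.

Now let $\omega$ and $z$ be independent and uniformly distributed on the unit sphere and on $\{|z|\leq\frac12\}$. The law of $Y=\omega+D_\omega^{-1}z$ is rotation invariant. By homogeneity of $h$,
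\[
\int\delta(\omega)\dd\omega=\big(\mathbb E|Y|-1\big)\int h(\omega)\dd\omega.
\]
Since $1+z\cdot\omega\geq\frac12$, we have $1+z\cdot\omega\leq|Y|\leq1+z\cdot\omega+\alpha^2$. Thus $0\leq\mathbb E|Y|-1\leq\alpha^2$, and $h(\omega)\leq1$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:ac}
Suppose that $q$ does not satisfy \eqref{eq:range}. If $(v_n)$ satisfies \eqref{eq:vn}, then the sequence $(\one_{S^c}\nabla v_n)$ is admissible and $b$ vanishes on it.
\end{thm}

\begin{proof}
The map $Jf=\rho^{-1}\one_{S^c}f$ is an isometry of $L^1(\mathrm dx,\R^d)$ into $L^1(w,\R^d)$. Suppose that $u=(u_n)$ is bounded in $W^{1,2}(\T^d)$ and $\lim_n\|u_n\|_2=0$. Then $(J\nabla u_n)$ is admissible. Indeed, $\lim_n\nabla u_n=0$ weakly in $L^2$, and by Corollary \ref{cor:trunc}(ii) it is enough to check \eqref{eq:adm} when $u$ satisfies \eqref{eq:vn}, which we have done. Denote the value of $b$ on $(J\nabla u_n)$ by $B(u)$.

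It is enough to prove that $B(v)\leq0$ for all $v=(v_n)$ satisfying \eqref{eq:vn}. To see this, apply that inequality to $\pm\beta v_n$ with smooth $\beta$. It shows that $b$ vanishes on $(\beta J\nabla v_n)$. As $\beta\to\rho$ in $L^1(\mathrm dx)$, these sequences converge to $(\one_{S^c}\nabla v_n)$ in $L^1(w,\R^d)$, uniformly in $n$, and the theorem follows.

We may assume that $\|\nabla v_n\|_\infty\leq1$. Fix $N\in\N$, $0<\alpha\leq1$, $K>0$ and $r>2$, to be chosen at the end. Define functions $v_n^\omega$ of mean zero by
\[
\widehat{v_n^\omega}(\xi)=\frac{|\xi|^2}{|D_\omega\xi|^2}\,\widehat{v_n}(\xi),\qquad\xi\in\Z^d\setminus\{0\}.
\]
The multiplier lies in $[\alpha^2,1]$, so $B(v^\omega)$ is defined. Its mean $\Lambda=\int|\xi|^2|D_\omega\xi|^{-2}\dd\omega$ does not depend on $\xi$. If $t$ is the angle between $\omega$ and $\xi$, then $|D_\omega\xi|^2\leq(1+\alpha^{-2}t^2)|\xi|^2$. Hence \eqref{eq:Phi} gives
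\begin{equation}\label{eq:Lambda}
\Lambda\gtrsim\alpha^{-2}\Phi(\alpha^2).
\end{equation}
By the definition of $\Lambda$ and the Parseval identity,
\begin{equation}\label{eq:parseval}
\int\nabla v_n^\omega\dd\omega=\Lambda\nabla v_n,\qquad\int\|D_\omega\nabla v_n^\omega\|_2^2\dd\omega=\Lambda\|\nabla v_n\|_2^2\leq\Lambda.
\end{equation}
The multiplier of Theorem \ref{thm:riesz} with $D=D_\omega$ maps $D_\omega^{-1}\nabla v_n$ to $D_\omega\nabla v_n^\omega$. As $D_\omega^{-1}$ is a contraction,
\begin{equation}\label{eq:Lr}
\|D_\omega\nabla v_n^\omega\|_r\lesssim_r1,
\end{equation}
uniformly in $n$, $\omega$ and $\alpha$.

Let $h$ be given by Lemma \ref{lem:support}. Apply Lemma \ref{lem:taylor} to each $h(x,\cdot)$, obtaining $h^\omega(x,\cdot)$ and $\delta(x,\omega)$, and introduce the weight
\[
s(x,\omega)=K\big(1+\alpha^{-2}\delta(x,\omega)\big).
\]
It satisfies
\begin{equation}\label{eq:s}
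s\geq K,\qquad\frac\delta s\leq\frac{\alpha^2}K,\qquad\iint s\dd x\dd\omega\leq2K.
\end{equation}
For fixed $\omega$ and $|z|\leq\frac14$, we use \eqref{eq:support} with $f_n=J\nabla v_n^\omega$ and $\theta=J\big(s(\cdot,\omega)(\omega+D_\omega^{-1}z)\big)$. By homogeneity of $h$, the density $\rho$ cancels. The expressions under the limit are equicontinuous in $z$, so we may integrate against $\pi(z)\dd z$. This gives
\[
N^{-\frac1{q'}}B(v^\omega)\leq\frac3N\int s\dd x+\lim_n\int s\Big(h^\omega\Big(x,\frac{\nabla v_n^\omega}s\Big)-h^\omega(x,0)\Big)\dd x.
\]
Apply \eqref{eq:taylor} to the last integrand. The linear term is the product of $\nabla v_n^\omega$ with a fixed bounded field, so it does not contribute to the limit. By \eqref{eq:Lr} and \eqref{eq:s},
\[
N^{-\frac1{q'}}B(v^\omega)\leq\frac3N\int s\dd x+\frac{C'\alpha^2}K\lim_n\|D_\omega\nabla v_n^\omega\|_2^2+C_rK^{1-r},
\]
where $C_r$ depends only on $r$ and $d$.

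For fixed $\alpha$, the maps $\omega\mapsto\nabla v_n^\omega\in L^2$ are Lipschitz, uniformly in $n$. Hence integration in $\omega$ commutes with $\lim_n$ and, by approximation with Riemann sums, with $B$. Using \eqref{eq:parseval} and \eqref{eq:s}, we arrive at
\[
N^{-\frac1{q'}}\Lambda B(v)\leq\frac{6K}N+\frac{C'\alpha^2\Lambda}K+C_rK^{1-r}.
\]
Take $K=\alpha(N\Lambda)^{1/2}$. In view of \eqref{eq:Lambda} and $\Lambda\geq\alpha^2$,
\begin{equation}\label{eq:final}
B(v)\lesssim_r\frac{N^{\frac12-\frac1q}\,\alpha^2}{\Phi(\alpha^2)^{1/2}}+\frac N{\alpha^2}\big(N\Phi(\alpha^2)\big)^{\frac{1-r}2}.
\end{equation}

Finally, put $\alpha=N^{-\gamma}$. If $d=2$, then $q<3$, and we choose $\gamma$ so that $\max(0,1-\frac2q)<\gamma<\frac13$. If $d\geq3$, we choose $\gamma=\frac18$. By \eqref{eq:Phi}, the quantity $N\Phi(\alpha^2)$ grows at least as a positive power of $N$ in both cases. So the second term in \eqref{eq:final} tends to $0$ as $N\to\infty$, once $r$ is fixed large enough. The first term is of order
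\[
N^{\frac12-\frac1q-\frac\gamma2}\ \text{ for }d=2,\qquad\frac{N^{\frac12-\frac1q}}{(\log N)^{1/2}}\ \text{ for }d=3,\qquad N^{\frac12-\frac1q}\ \text{ for }d\geq4.
\]
Since $q$ does not satisfy \eqref{eq:range}, it tends to $0$ as well. Thus $B(v)\leq0$.
\end{proof}

To apply these theorems we use the gliding hump argument. If $(y_n)$ is weakly null in $\ell^q$ and $\|y_n\|\geq2c>0$, then, after passing to a subsequence, there are disjointly supported unit vectors $e_n\in\ell^{q'}$ with $\langle e_n,y_n\rangle\geq c$.

\begin{proof}[Proof of Theorem \ref{B}]
Let $w$ be the Lebesgue measure and $S=\emptyset$, so that $X=W^{1,1}(\T^d)$. Suppose that an operator $T:X\to\ell^q$ of norm $1$ is not completely continuous. Then there are a weakly null sequence $(u_n)$ and vectors $e_n$ as above with $\langle e_n,Tu_n\rangle\geq c>0$. We have $\|u_n\|_1\to0$ by the Rellich theorem. The gradients $\nabla u_n$ are uniformly integrable, being weakly convergent in $L^1$. Corollary \ref{cor:trunc}(ii) provides a sequence $(v_n)$ satisfying \eqref{eq:vn} and $\langle e_n,Tv_n\rangle\geq c/2$. Hence $b\big((\nabla v_n)\big)\geq c/2$, which contradicts Theorem \ref{thm:ac}.
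\end{proof}

\section{Isomorphic properties of $W^{1,1}(\T^d)$ and $C^1(\T^d)$}\label{sec:appl}

Denote by $\mathcal Pu=\big(\int\nabla\varphi_n\cdot\nabla u\dd x\big)_n$ the operator from Theorem \ref{A}.

\begin{proof}[Proof of Theorem \ref{C}]
The sequence $(\varphi_n)$ is bounded in $W^{1,2}$ and tends to $0$ uniformly, so it is weakly null in $W^{1,2}$ and in $W^{1,1}$. On the other hand, $\|\mathcal P\varphi_n\|_{\ell^q}\geq\|\nabla\varphi_n\|_2^2$ is bounded away from $0$. Therefore, under \eqref{eq:range}, the bounded operator $\mathcal P:W^{1,1}(\T^d)\to\ell^q$ is not completely continuous. Since $\ell^q$ is reflexive, this proves (i).

The property that all operators into $\ell^q$ are completely continuous passes to complemented subspaces. Theorem \ref{B} and the preceding paragraph thus give (iii), with $q=\frac52$ for $m=2$ and $q=2$ for $m=3$. The same remark with $q=2$ shows that $\ell^2$ is not complemented in $W^{1,1}(\T^d)$ for $d\leq3$.

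Let $d\geq4$. As $(\nabla\varphi_n)$ is weakly null in $L^2$, we may pass to a subsequence whose Gram matrix $\Gamma$ has off-diagonal part of Hilbert--Schmidt norm less than $\inf_n\|\nabla\varphi_n\|_2^2$. Then $\Gamma$ is bounded and invertible on $\ell^2$. We keep the notation $\mathcal P$ for the operator defined by this subsequence. The formula
\[
Ea=\sum_n(\Gamma^{-1}a)_n\varphi_n
\]
defines a bounded operator $E:\ell^2\to W^{1,2}(\T^d)$ with $\mathcal PE=\mathrm{id}_{\ell^2}$. Hence $E\mathcal P$ is a bounded projection of $W^{1,1}(\T^d)$ onto a copy of $\ell^2$, which completes the proof of (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $1<q<3$ and let $T:C^1(\T^2)\to\ell^q$ be $1$-summing. Take $w$ as in \eqref{eq:pietsch} and add the Lebesgue measure to it. Then $T$ extends to an operator of norm at most $1$ on the space $X$ of Section \ref{sec:cc}.

Suppose that $T$ is not compact on $C^1(\T^2)$. Choose a bounded sequence $(u_n)$ in $C^1(\T^2)$ with $\|Tu_n-Tu_k\|\geq2c>0$ for $n\neq k$. We may assume that $(u_n)$ converges uniformly and $(\nabla u_n)$ converges weakly in $L^2(w,\R^2)$. The differences $v_n=u_{2n}-u_{2n+1}$ then satisfy \eqref{eq:vn} and are weakly null in $X$. Passing to a subsequence, we find disjointly supported unit vectors $e_n\in\ell^{q'}$ with $\langle e_n,Tv_n\rangle\geq c$. The sequence $f=(\nabla v_n)$ is admissible, and Theorems \ref{thm:sing} and \ref{thm:ac} give the contradiction
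\[
c\leq b(f)=b(\one_Sf)+b(\one_{S^c}f)=0.
\]
So $T$ is compact. A Hilbert space quotient of $C^1(\T^2)$ is separable, and a compact operator cannot map onto $\ell^2$. This gives the second assertion.

Now let $d\geq4$, and let $\mathcal P$ and $E$ be as in the previous proof. The restriction of $\mathcal P$ to $C^1(\T^d)$ is $1$-summing, by \eqref{eq:main} and \eqref{eq:pietsch}. The image under $E$ of the unit ball of $\ell^2$ is bounded in $W^{1,2}$, so Corollary \ref{cor:trunc}(i) applies to it. We obtain a constant $L$ such that for each $a\in\ell^2$ there is $v\in C^1(\T^d)$ with
\[
\|v\|_{C^1}\leq L\|a\|_{\ell^2},\qquad\|a-\mathcal Pv\|_{\ell^2}=\|\mathcal P(Ea-v)\|_{\ell^2}\leq\tfrac12\|a\|_{\ell^2}.
\]
Repeating this for the remainder $a-\mathcal Pv$ and summing a geometric series, we conclude that $\mathcal P$ maps $C^1(\T^d)$ onto $\ell^2$.
\end{proof}

\end{document}
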